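\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{reduction}{Reduction}

\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LP}{\mathit{LP}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\KSC}{\texttt{Weighted $k$-Set Cover}}

\title{Covering by Sets of Bounded Size: Going Below the Harmonic Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
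It has been known since the 1970s that the greedy algorithm approximates weighted Set Cover with sets of size at most $k$ within the harmonic number $H_k = \ln k + O(1)$. The best known hardness result is $\ln k - O(\ln \ln k)$. The improvements over $H_k$ that we are aware of save an additive term that is less than $1$ for unit weights, and that tends to $0$ with $k$ for general weights. This leaves open whether $H_k$ is the right answer up to an additive constant.

We show that it is not. Our main result is a randomized polynomial time algorithm for the weighted problem whose approximation ratio is $\ln k - \Omega(\log \log^* k)$. The guarantee is relative to the standard linear program, so it also improves the Lov\'asz--Stein bound by an unbounded additive term. Since this term grows very slowly, we also give an $(H_k - 1/110)$-approximation for every $k \geq 2$. A step of the main proof resembles an idea from the maximization of sums of submodular and linear functions: a set is replaced by a random subsample of it, and the linear term is rescaled to match.
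\end{abstract}

\section{Introduction} \label{sec:introduction}

Set Cover is one of the basic problems of combinatorial optimization, and in many of its uses the sets are much smaller than the ground set. The relevant guarantees then depend on the size of the largest set. Such guarantees have been studied from two directions.

The first direction is \emph{approximation algorithms}. In \KSC, we are given a ground set $\cN$ and a family $\cS$ of subsets of $\cN$ whose union is $\cN$. Each set $S \in \cS$ has at most $k$ elements and a weight $w_S \geq 0$. The task is to find a subfamily of minimum total weight that covers $\cN$, and we denote this minimum by $\OPT$. Johnson~\cite{johnson} and Lov\'asz~\cite{lovasz} proved for unit weights, and Chv\'atal~\cite{chvatal} for general weights, that the greedy algorithm has approximation ratio $H_k = \sum_{i = 1}^k 1/i$. Building on Feige~\cite{feige}, Trevisan~\cite{trevisan} showed that it is NP-hard to obtain a ratio of $\ln k - C \ln \ln k$, for some constant $C$.

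The second direction is \emph{extremal combinatorics}. Let $\LP$ be the minimum weight of a fractional cover. The analysis of the greedy algorithm shows that $\OPT \leq H_k \cdot \LP$. For unit weights this inequality is the Lov\'asz--Stein theorem~\cite{lovasz,stein}, a standard tool for constructing covering designs, covering codes and dominating sets.

A long line of work has tried to go below $H_k$. For unit weights, the ratio was improved to $H_k - 1/6$ by Goldschmidt et al.~\cite{ghy}, to $H_k - 1/3$ by Halld\'orsson~\cite{halldorsson}, and to $H_k - 1/2$ by Duh and F\"urer~\cite{duh}. Further work~\cite{levin,ack} led to the bound of F\"urer and Yu~\cite{furer}, which is about $H_k - 0.64$ for large $k$. Less is known for general weights. Hassin and Levin~\cite{hassin} obtained $H_k - \Omega(k^{-8})$, and Gupta et al.~\cite{gupta} used a non-oblivious local search to obtain $H_k - \Omega(\log^2 k / k)$. Gupta et al.\ also asked where the truth lies between the algorithms and Trevisan's bound. To the best of our knowledge, it has remained possible that the optimal ratio is $H_k - O(1)$, and for general weights even $H_k - o(1)$. Our main result excludes both possibilities. Here $\ln^* k$ is the number of times the natural logarithm must be applied to $k$ to reach a value of at most $1$.

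\begin{restatable}{theorem}{thmMain} \label{thm:main}
There is a randomized polynomial time algorithm for \KSC{} that, for every $k \geq 2$, outputs a cover whose expected weight is at most $(\ln k - \tfrac{1}{7} \ln \ln^* k + 10) \cdot \LP$.
\end{restatable}

The theorem has two consequences that appear to be new even for unit weights. First, the integrality gap of the linear program is at most $\ln k - \omega(1)$. Second, Trevisan's bound cannot be strengthened to $\ln k - O(1)$ unless $\mathrm{NP} \subseteq \mathrm{BPP}$. The theorem does not identify the optimal lower order term, as a large gap remains between $\ln \ln^* k$ and $\ln \ln k$. Moreover, its bound is below $H_k$ only for enormous values of $k$. Our second result gives a saving that is the same for all $k$.

\begin{restatable}{theorem}{thmConstant} \label{thm:constant}
There is a randomized polynomial time algorithm for \KSC{} that, for every $k \geq 2$, outputs a cover whose expected weight is at most $(H_k - \tfrac{1}{110}) \cdot \OPT$.
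\end{restatable}

Our approach can be compared with the work of Bodek and Feldman~\cite{bodek} on maximizing the sum of a submodular function $g$ and a linear function $\ell$. They call an algorithm an $(\alpha, \beta)$-approximation if its value is at least $\alpha \cdot g(O) + \beta \cdot \ell(O)$ for every set $O$. For monotone $g$ and non-positive $\ell$, earlier techniques~\cite{svw,feldman,lu} give $(1 - e^{-\beta}, \beta)$-approximation, and Bodek and Feldman prove that this trade-off is optimal in the value oracle model. Set Cover fits this framework. Price each element by the cheapest set containing it, let $g$ be the total price of the covered elements, and let $-\ell$ be the weight of the chosen sets. The prices add up to at most $k \cdot \OPT$, so buying the uncovered elements one at a time gives the ratio $\beta + k e^{-\beta}$. The minimum of this expression is $\ln k + 1$. We keep this trade-off, stop at $\beta = \ln (k / \lambda)$ for a slowly growing $\lambda$, and look for a cheaper way to cover the rest.

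Our analysis of this step resembles the idea behind the main algorithm of~\cite{bodek}. That algorithm judges a set by the expected value of a random subsample of it, together with a rescaled linear term.\footnote{Auxiliary functions based on subsampling were used earlier, without a linear term, by Feige et al.~\cite{fmv} and by Filmus and Ward~\cite{filmus}.} We apply a similar operation to the sets of a fractional cover. Each set is replaced by a subsample that keeps each element with probability $p$, and its coefficient in the linear cost is multiplied by $1/p$. The result is still a fractional cover, and its sets are small enough that some of them remain entirely uncovered after the first phase. Moving all the weight to these sets makes the cover very cheap. The subsampling takes place in the analysis only.

The algorithm itself is short. It samples sets according to the linear program for time $\ln(k/\lambda)$, using exponential clocks as in Buchbinder et al.~\cite{bns}, and then runs the greedy algorithm.\footnote{Sampling followed by a repair step is a standard scheme. Saket and Sviridenko~\cite{saket} used it to go below $\ln k$ when each element belongs to few sets. The matching step behind Theorem~\ref{thm:constant} goes back to the work on unit weights~\cite{ghy,halldorsson,duh}.} Its analysis is a dichotomy. If the uncovered elements of a typical set often belong together to other sets, then they tend to be covered in batches, and the usual harmonic analysis has slack. Otherwise, they are covered almost independently, and the subsampled fractional cover is available. The second case is related to the nibble method of R\"odl~\cite{rodl}, which gives nearly optimal covers when $k$ is fixed and all codegrees tend to zero~\cite{frankl,kahn}. We make no assumption on codegrees. Instead, a pigeonhole argument over time scales shows that one of the two cases must occur.

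\paragraph{Paper Structure.} Section~\ref{sec:preliminaries} fixes notation and recalls the guarantee of the greedy algorithm. Section~\ref{sec:sampling} presents our algorithm and a first bound on its cost. Theorems~\ref{thm:main} and~\ref{thm:constant} are proved in Sections~\ref{sec:large} and~\ref{sec:constant}, respectively.

\section{Preliminaries} \label{sec:preliminaries}

\paragraph{Notation.} We write $\one[\cE]$ for the indicator of an event $\cE$, and $y(A) = \sum_{u \in A} y_u$ for a vector $y$ indexed by $\cN$. Given a set $A$ and $p \in [0, 1]$, the \emph{subsample} $A(p)$ contains each element of $A$ independently with probability $p$. We let $H_0 = 0$, and we use the bounds $H_k \leq \ln k + 1$ and $H_m \leq 2\sqrt{m}$. A sum over $(u, v) \in A$ ranges over the ordered pairs of distinct elements of $A$.

\paragraph{Fractional Covers.} A fractional cover is a vector $x \in \mathbb{R}_{\geq 0}^{\cS}$ such that $\sum_{S \ni u} x_S \geq 1$ for every $u \in \cN$. Its weight is $\sum_S x_S w_S$. We allow $\cS$ to contain several copies of the same set. The following reduction is standard, and its proof appears in Appendix~\ref{app:standard}.

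\begin{reduction} \label{red:exact}
We may assume that $\LP = 1$, and that we have an optimal fractional cover $x$ obeying $\sum_{S \ni u} x_S = 1$ for every $u \in \cN$.
\end{reduction}

From now on $x$ is such a cover. We write $\mu_S = x_S w_S$, so that $\sum_S \mu_S = 1$. For distinct elements $u, v$ and a set $A \subseteq \cN$, let
\[
	d(u, v) = \sum_{S \supseteq \{u, v\}} x_S
	\qquad \text{and} \qquad
	\nu(A) = \sum_{S \colon S \cap A \neq \varnothing} x_S
	\enspace.
\]
We call $d(u, v)$ the \emph{codegree} of $u$ and $v$. Reduction~\ref{red:exact} gives $\nu(\{u\}) = 1$, $\nu(\{u, v\}) = 2 - d(u, v)$ and $\nu(A) \leq |A|$.

\paragraph{The Greedy Algorithm.} To cover a set $U \subseteq \cN$, the greedy algorithm repeatedly buys a set minimizing the ratio between its weight and the number of elements of $U$ that it newly covers. Let the \emph{charge} $y_u$ of an element $u \in U$ be this ratio at the step in which $u$ is covered, and let $y_u = 0$ for $u \notin U$. The greedy algorithm pays exactly $y(\cN)$. The next lemma is due to Chv\'atal~\cite{chvatal}, and we recall its proof in Appendix~\ref{app:standard}.

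\begin{lemma} \label{lem:greedy}
For every $S \in \cS$ and $A \subseteq S$, we have $y(A) \leq w_S \cdot H_{|A \cap U|}$. In particular, $y_u \leq w_S$ for every $u \in S$.
\end{lemma}

\section{The Sampling Phase} \label{sec:sampling}

Both of our theorems use Algorithm~\ref{alg:main}, which has an integer parameter $1 \leq \lambda \leq k$.\footnote{We describe the algorithm with exact exponential variables. Only their order and their comparison with $T$ matter, and these can be sampled in polynomial time up to an exponentially small error in total variation. Returning the cheaper of the result and the plain greedy cover makes the effect of this error negligible, and the constants in both theorems have enough slack to absorb it.} We refer to the loop as the \emph{sampling phase}.

\begin{algorithm}[ht]
\caption{\texttt{Greedy with a Random Head Start} $(\lambda)$} \label{alg:main}
\DontPrintSemicolon
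Let $x$ be the fractional cover of Reduction~\ref{red:exact}, and let $T \gets \ln(k / \lambda)$.\\
For every $S \in \cS$, draw an independent exponential time $\tau_S$ of rate $x_S$ ($\tau_S = \infty$ if $x_S = 0$).\\
\For{every set $S$ with $\tau_S \leq T$, in increasing order of $\tau_S$}
{
	\lIf{$S$ contains an uncovered element}{buy $S$.}
}
Cover the remaining elements using the greedy algorithm. \label{line:finish}\\
\Return all the sets bought.
\end{algorithm}

Let $U_t$ be the set of elements that belong to no set $S$ with $\tau_S \leq t$, and let $\cF_t$ be the history of the clocks up to time $t$. We write $m_S(t) = |S \cap U_t|$ and $L(t) = k e^{-t}$, so that $L(T) = \lambda$. In the rest of the paper, $y$ is the vector of charges of the greedy algorithm on $U_T$.

The process $U_t$ is a finite Markov chain that moves from $U$ to $U \setminus R$ at rate $x_R$, for each $R \in \cS$. Since the clocks are memoryless, for $s \leq t$ and $A \subseteq U_s$ we have
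\begin{equation} \label{eq:survival}
	\Pr[A \subseteq U_t \mid \cF_s] = e^{-(t - s) \nu(A)}
	\enspace.
\end{equation}
Hence, $m_S(t) / L(t)$ is a non-negative martingale whose initial value is at most $1$, and $\bE[m_S(t)] \leq L(t)$. A set $S$ is bought at rate $x_S$ as long as it meets $U_t$. Thus, the expected cost of the sampling phase is
\begin{equation} \label{eq:phase_cost}
	\sum_S \mu_S \int_0^T \Pr[m_S(t) \geq 1] \, dt \leq T
	\enspace.
\end{equation}

The following quantity measures the average codegree among the uncovered elements of a set at time $t$ (an empty sum is zero).
\[
	D(t) = \sum_S \mu_S \cdot \bE\left[\sum_{(u, v) \in S \cap U_t} \frac{d(u, v)}{m_S(t)^2}\right]
	\enspace.
\]
Our first lemma shows that large codegrees improve the harmonic bound.

\begin{lemma} \label{lem:harmonic}
The expected cost of Algorithm~\ref{alg:main} is at most $H_k - \frac{1}{2} \int_0^T D(t) \, dt$.
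\end{lemma}
\begin{proof}
By Reduction~\ref{red:exact} and Lemma~\ref{lem:greedy}, the greedy algorithm pays
\[
	y(\cN) = \sum_S x_S \cdot y(S) \leq \sum_S \mu_S \cdot H_{m_S(T)}
	\enspace.
\]
Fix a set $S$ and a state $U_t$ with $m = m_S(t) \geq 1$, and let $j_R = |R \cap S \cap U_t|$. If the clock of $R$ rings, then $H_{m_S(t)}$ decreases by
\[
	\sum_{i = 0}^{j_R - 1} \frac{1}{m - i}
	\geq
	\sum_{i = 0}^{j_R - 1} \left(\frac{1}{m} + \frac{i}{m^2}\right)
	=
	\frac{j_R}{m} + \frac{j_R(j_R - 1)}{2m^2}
	\enspace.
\]
Double counting gives $\sum_R x_R j_R = m$ and $\sum_R x_R j_R (j_R - 1) = \sum_{(u, v) \in S \cap U_t} d(u, v)$. Taking expectations and summing over $S$, we get
\[
	\frac{d}{dt} \sum_S \mu_S \cdot \bE[H_{m_S(t)}]
	\leq
	-\sum_S \mu_S \cdot \Pr[m_S(t) \geq 1] - \frac{D(t)}{2}
	\enspace.
\]
At time $0$, the differentiated sum is at most $H_k$. The lemma follows by integrating over $[0, T]$ and adding the cost of the sampling phase, which is the left side of~\eqref{eq:phase_cost}.
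\end{proof}

\section{An Unbounded Improvement for Large Sets} \label{sec:large}

This section is devoted to our main result, restated below.
\thmMain*

Throughout the section $\lambda \geq 2$. We need two definitions, both relative to a time $t \geq 0$.
\begin{itemize}
	\item A set $S$ is \emph{tame} at time $t$ if $m_S(s) \leq \lambda L(s)$ for every $s \in [0, t]$, and it is \emph{wild} otherwise. By the maximal inequality for non-negative martingales, $S$ is wild with probability at most $1/\lambda$.
	\item Let $\eps(t) = e^{-L(t)^3}$. Two distinct elements $u, v$ are \emph{close} at time $t$ if $d(u, v) > \eps(t)$.
\end{itemize}
Let $c_S(t)$ be the number of ordered pairs of elements of $S \cap U_t$ that are close at time $t$, and let
\[
	\Pi(t) = \frac{1}{L(t)^2} \sum_S \mu_S \cdot \bE\big[\one[\text{$S$ is tame at time $t$}] \cdot c_S(t)\big]
	\enspace.
\]
Informally, $\Pi(t)$ is the fraction of close pairs in a typical set. The proof of the theorem rests on two lemmata. The first says that a large value of $\Pi(t)$ forces a saving in Lemma~\ref{lem:harmonic} during a window preceding $t$. The second says that a small value of $\Pi(t)$ makes the greedy algorithm cheap.

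\begin{lemma} \label{lem:close}
If $1 / \eps(t) \leq t \leq T$, then $\Pi(t) \leq 2\lambda^2 \int_{t - 1/\eps(t)}^t D(s) \, ds$.
\end{lemma}

\begin{lemma} \label{lem:subsample}
If $t \geq 0$ and $L(t) \geq \lambda^3$, then $\bE[y(\cN)] \leq 7 + \lambda^4 \cdot \Pi(t)$.
\end{lemma}

We first derive the theorem from these lemmata, and then prove them in Sections~\ref{ssc:close} and~\ref{ssc:subsample}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda = \lfloor (\ln^* k / 4)^{1/7} \rfloor$. If $\lambda < 2$, then $\frac{1}{7} \ln \ln^* k < \frac{1}{7} \ln 512 < 1$, and it suffices to run the greedy algorithm, whose cost is at most $H_k \leq \ln k + 1$. Otherwise, we run Algorithm~\ref{alg:main}. In this case
\[
	\ln \lambda \geq \tfrac{1}{7} \ln \ln^* k - \tfrac{1}{7} \ln 4 - \ln \tfrac{3}{2} \geq \tfrac{1}{7} \ln \ln^* k - 0.61
	\enspace,
\]
so it is enough to bound the expected cost by $\ln k - \ln \lambda + 9$.

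Let $J = \lambda^7$, and define $L_1 = \lambda^3$ and $L_{j + 1} = L_j \cdot \exp(e^{L_j^3})$. Since $L_j \geq 8$, we have $\ln \ln L_{j + 1} \leq L_j^3 + 1 \leq e^{L_j}$, and thus $\ln^* L_{j + 1} \leq \ln^* L_j + 3$. Consequently,
\[
	\ln^* L_{J + 1} \leq \lambda^3 + 3\lambda^7 < 4\lambda^7 \leq \ln^* k
	\enspace,
\]
which implies $L_{J + 1} < k$. The times $t_j = \ln(k / L_j)$ therefore satisfy $0 < t_{J + 1} < \dots < t_1 < T$. They also satisfy $L(t_j) = L_j$ and $t_{j + 1} = t_j - 1/\eps(t_j)$.

If $\int_0^T D(t) \, dt \geq 2 \ln \lambda$, then Lemma~\ref{lem:harmonic} bounds the expected cost by $H_k - \ln \lambda \leq \ln k - \ln \lambda + 1$. Otherwise, since $D$ is non-negative, there is an index $1 \leq j \leq J$ such that
\[
	\int_{t_{j + 1}}^{t_j} D(t) \, dt \leq \frac{2 \ln \lambda}{\lambda^7} \leq \lambda^{-6}
	\enspace.
\]
Lemma~\ref{lem:close} now gives $\Pi(t_j) \leq 2\lambda^{-4}$, and so $\bE[y(\cN)] \leq 9$ by Lemma~\ref{lem:subsample}. By~\eqref{eq:phase_cost}, the sampling phase adds at most $T = \ln k - \ln \lambda$ in expectation.
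\end{proof}

\subsection{Tracing Close Pairs Back in Time} \label{ssc:close}

A pair of codegree $d$ survives longer than a pair of unrelated elements, but this advantage takes about $1/d$ time to build up. Thus, a close pair that is seen at time $t$ has been contributing to $D$ for a long time before $t$.

\begin{proof}[Proof of Lemma~\ref{lem:close}]
Fix a set $S$ and a pair $(u, v) \in S$ that is close at time $t$, and write $d = d(u, v)$ and $\eps = \eps(t)$. For $s \leq t$, let $\cE_s = \cE_s(S, u, v)$ be the event that $S$ is tame at time $s$ and $u, v \in U_s$. This event is determined by $\cF_s$, and $\cE_t \subseteq \cE_s$. By~\eqref{eq:survival}, $\Pr[\cE_t] \leq e^{-(t - s)(2 - d)} \cdot \Pr[\cE_s]$. Since $L(s) = e^{t - s} L(t)$, it follows that
\[
	\int_{t - 1/\eps}^t \frac{d \cdot \Pr[\cE_s]}{L(s)^2} \, ds
	\geq
	\frac{\Pr[\cE_t]}{L(t)^2} \int_{t - 1/\eps}^t d \cdot e^{-(t - s)d} \, ds
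	=
	(1 - e^{-d/\eps}) \cdot \frac{\Pr[\cE_t]}{L(t)^2}
	\geq
	\frac{\Pr[\cE_t]}{2L(t)^2}
	\enspace,
\]
where the last inequality holds because $d > \eps$. We multiply this inequality by $\mu_S$, and sum over all sets $S$ and all their close pairs. The rightmost side becomes $\Pi(t) / 2$. On the event $\cE_s$ we have $m_S(s) \leq \lambda L(s)$, so the leftmost side becomes at most $\lambda^2 \int_{t - 1/\eps}^t D(s) \, ds$.
\end{proof}

\subsection{Subsampling the Fractional Cover} \label{ssc:subsample}

We now turn to Lemma~\ref{lem:subsample}. Fix a time $t$ as in the lemma, and note that $t < T$. The words tame, wild and close refer to this time. We abbreviate $L = L(t)$, $\eps = \eps(t)$, $m_S = m_S(t)$ and $c_S = c_S(t)$, and we set
\[
	q = e^{-(T - t)} = \frac{\lambda}{L}
	\enspace, \qquad
	p = \frac{\lambda^3}{L} \leq 1
	\qquad \text{and} \qquad
	\delta = L\sqrt{\eps}
	\enspace.
\]
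By~\eqref{eq:survival}, given $\cF_t$, each element of $U_t$ remains in $U_T$ with probability $q$.

Sets with a very large number of uncovered elements can create correlations between many elements at once, so we set aside the elements that depend on them. For $u \in U_t$, let
\[
	\sigma(u) = \sum_{R \ni u} x_R \cdot \min\{1, \eps m_R\}
	\enspace,
\]
and call $u$ \emph{crowded} if $\sigma(u) > \delta$. For a tame set $S$, let $S^\circ$ consist of the elements of $S \cap U_t$ that are not crowded. Then $|S^\circ| \leq \lambda L$.

A \emph{piece} is a pair $(S, A)$ in which $S$ is tame and $\varnothing \neq A \subseteq S^\circ$. We replace $S$ by its subsample, and rescale its coefficient, by giving this piece the weight
\[
	z(S, A) = \frac{x_S}{p} \cdot \Pr[S^\circ(p) = A]
	\enspace.
\]
The probability here is over the subsample alone. For distinct $u, v \in S^\circ$, we have
\begin{equation} \label{eq:marginals}
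	\sum_{A \ni u} z(S, A) = x_S
	\qquad \text{and} \qquad
	\sum_{A \ni u, v} z(S, A) = p \cdot x_S
	\enspace.
\end{equation}
Let $\cP_u$ be the collection of pieces $(S, A)$ such that $u \in A$ and no element of $A$ is close to $u$. The total weight $\bar{Z}_u = \sum_{(S, A) \in \cP_u} z(S, A)$ of these pieces is at most $1$ by~\eqref{eq:marginals}. The crowded elements, the pieces, their weights and the collections $\cP_u$ are all determined by $\cF_t$.

Next, we discard the pieces that lose an element by time $T$, and increase the weights of the others to compensate. Formally, let
\[
	b(A) = q^{1 - \nu(A)} \cdot \one[A \subseteq U_T]
	\qquad \text{and} \qquad
	Z_u = \sum_{(S, A) \in \cP_u} z(S, A) \cdot b(A)
	\enspace.
\]
By~\eqref{eq:survival}, $\bE[b(A) \mid \cF_t] = q$. Thus, this step multiplies the expected cost by $q$. The following lemma shows that it nearly preserves the coverage of every element that survives.

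\begin{lemma} \label{lem:concentration}
For every $u \in U_t$, we have $\bE\big[|Z_u - \bar{Z}_u| \mid \cF_t, u \in U_T\big] \leq 1/\lambda$.
\end{lemma}
\begin{proof}
All expectations in this proof are conditioned on $\cF_t$ and on $u \in U_T$. Consider two pieces $(S, A), (S', A') \in \cP_u$. By~\eqref{eq:survival}, a subset $B \subseteq U_t$ that contains $u$ is contained in $U_T$ with conditional probability $q^{\nu(B) - 1}$. Hence, $\bE[b(A)] = 1$, and so $\bE[Z_u] = \bar{Z}_u$. Similarly,
\[
	\bE[b(A) \cdot b(A')] = q^{1 - \nu(A) - \nu(A') + \nu(A \cup A')} = q^{-o(A, A')}
	\enspace,
\]
where $o(A, A')$ is the sum of $x_R$ over the sets $R$ that meet both $A$ and $A'$ but do not contain $u$. Let $M = \lambda L$. Since $0 \leq o(A, A') \leq |A| \leq M$, convexity gives $q^{-o(A, A')} - 1 \leq q^{-M} \cdot o(A, A') / M$. Therefore,
\begin{equation} \label{eq:variance}
	\mathrm{Var}[Z_u]
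	\leq
	\frac{q^{-M}}{M} \sum_{(S, A) \in \cP_u} z(S, A) \sum_{(S', A') \in \cP_u} z(S', A') \cdot o(A, A')
	\enspace.
\end{equation}

For a set $R \in \cS$ that does not contain $u$, let $I(R)$ be the total weight $z(S', A')$ of the pieces of $\cP_u$ for which $A'$ meets $R$. We claim that $I(R) \leq \min\{1, \eps m_R\}$. The first bound holds since $\bar{Z}_u \leq 1$. For the second, consider an element $v \in R \cap U_t$. If $v$ is close to $u$, then no piece of $\cP_u$ contains it. Otherwise, by~\eqref{eq:marginals}, the pieces of $\cP_u$ that contain $v$ have total weight at most $d(u, v) \leq \eps$. Summing over the $m_R$ choices of $v$ proves the claim.

The inner sum in~\eqref{eq:variance} can now be bounded as follows.
\[
	\sum_{(S', A') \in \cP_u} z(S', A') \cdot o(A, A')
	=
	\sum_{\substack{R \not\ni u \\ R \cap A \neq \varnothing}} x_R \cdot I(R)
	\leq
	\sum_{v \in A} \sigma(v)
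	\leq
	M\delta
	\enspace,
\]
where the last inequality holds since $A$ has no crowded elements. Thus, $\mathrm{Var}[Z_u] \leq q^{-M} \delta$. Using $1/q \leq L$ and $\lambda^2 \leq L$, we get
\[
	\lambda^2 \cdot \mathrm{Var}[Z_u]
	\leq
	L^{\lambda L + 2} \cdot e^{-L^3/2}
	\leq
	e^{2\lambda L^2 - L^3 / 2}
	\leq
	1
	\enspace,
\]
where the last inequality holds since $L \geq \lambda^3 \geq 4\lambda$. The lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

It remains to pay for the pieces and for everything that we have set aside.

\begin{proof}[Proof of Lemma~\ref{lem:subsample}]
Let $\deg_S(u)$ be the number of elements of $S \cap U_t$ that are close to $u$. We claim that every $u \in U_T$ obeys
\begin{equation} \label{eq:five}
	1
	\leq
	\frac{\sigma(u)}{\delta}
	+ \sum_{\text{wild } S \ni u} x_S
	+ p \sum_{\text{tame } S \ni u} x_S \deg_S(u)
	+ Z_u
	+ |Z_u - \bar{Z}_u|
	\enspace.
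\end{equation}
If $u$ is crowded, then the first term alone exceeds $1$. Otherwise, $u \in S^\circ$ for every tame set $S \ni u$. By Reduction~\ref{red:exact} and the first equality of~\eqref{eq:marginals}, the second term and the weights of all the pieces containing $u$ add up to $1$. Each such piece either belongs to $\cP_u$ or contains an element close to $u$. The pieces of the first kind have total weight $\bar{Z}_u \leq Z_u + |Z_u - \bar{Z}_u|$. By the second equality of~\eqref{eq:marginals}, the total weight of the pieces of the second kind is at most the third term. This proves the claim.

We multiply~\eqref{eq:five} by $y_u$ and sum over $u \in U_T$. The left side becomes $y(\cN)$. We bound the expected contributions of the five terms in order, using Lemma~\ref{lem:greedy}, the bound $H_m \leq 2\sqrt{m}$ and the equality $\sum_S \mu_S = 1$.

\begin{itemize}
	\item Since $\min\{1, \eps m_R\} \leq \sqrt{\eps m_R}$ and $y(R) \leq 2 w_R \sqrt{m_R}$, the first term contributes at most
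	\[
		\frac{1}{\delta} \sum_R x_R \cdot \bE[\min\{1, \eps m_R\} \cdot y(R)]
		\leq
		\frac{2\sqrt{\eps}}{\delta} \sum_R \mu_R \cdot \bE[m_R]
		\leq
		\frac{2 L \sqrt{\eps}}{\delta}
		=
		2
		\enspace.
	\]
	\item By the Cauchy--Schwarz inequality, the second term contributes at most
	\[
		\sum_S \mu_S \cdot \bE\big[\one[\text{$S$ is wild}] \cdot 2\sqrt{m_S(T)}\big]
		\leq
		2 \sum_S \mu_S \sqrt{\Pr[\text{$S$ is wild}] \cdot \bE[m_S(T)]}
		\leq
		2
		\enspace,
	\]
	where we used $\Pr[\text{$S$ is wild}] \leq 1/\lambda$ and $\bE[m_S(T)] \leq \lambda$.
	\item For $u \in S \cap U_t$ we have $y_u \leq w_S \cdot \one[u \in U_T]$, and therefore, $\bE[y_u \mid \cF_t] \leq q w_S$. Since $\sum_{u \in S \cap U_t} \deg_S(u) = c_S$, the third term contributes at most
	\[
		pq \sum_S \mu_S \cdot \bE\big[\one[\text{$S$ is tame}] \cdot c_S\big]
		=
		pq L^2 \cdot \Pi(t)
		=
		\lambda^4 \cdot \Pi(t)
		\enspace.
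	\]
	\item For the fourth term, summing over all pieces gives
	\[
		\sum_{u \in U_T} y_u Z_u
		\leq
		\sum_{(S, A)} z(S, A) \cdot b(A) \cdot y(A)
		\leq
		\sum_{(S, A)} z(S, A) \cdot b(A) \cdot 2 w_S \sqrt{|A|}
		\enspace.
	\]
	Given $\cF_t$, the expectation of $b(A)$ is $q$. Hence, by Jensen's inequality over the subsample, the conditional expectation of the rightmost side is at most
	\[
		\frac{2q}{p} \sum_{\text{tame } S} \mu_S \sqrt{p \cdot |S^\circ|}
		\leq
		\frac{2q}{p} \sqrt{p \lambda L}
		=
		\frac{2}{\lambda^2} \cdot \lambda^2
		=
		2
		\enspace.
	\]
	\item Averaging the bound $y_u \leq w_S$ over the sets $S \ni u$ with coefficients $x_S$ gives $y_u \leq \sum_{S \ni u} \mu_S$. By Lemma~\ref{lem:concentration}, the fifth term contributes at most
	\[
		\bE\left[\sum_{u \in U_t} \frac{q}{\lambda} \sum_{S \ni u} \mu_S\right]
		=
		\frac{1}{L} \sum_S \mu_S \cdot \bE[m_S]
		\leq
		1
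		\enspace.
	\]
\end{itemize}
These five bounds add up to $7 + \lambda^4 \cdot \Pi(t)$.
\end{proof}

\section{A Constant Improvement for Every Set Size} \label{sec:constant}

Our goal in this section is the following theorem from the introduction.
\thmConstant*

We run Algorithm~\ref{alg:main} with $\lambda = 1$, and give Line~\ref{line:finish} a second option. Consider the subsets of $U_T$ of size one or two that are contained in some set of $\cS$, and price each of them by the cheapest set containing it. A cheapest cover of $U_T$ by these subsets is a minimum weight edge cover in a graph with loops, and can be found in polynomial time~\cite[Chapter~27]{schrijver}. Replacing each subset by its cheapest set turns it into a cover by sets of $\cS$. The modified algorithm uses the cheaper of this cover and the greedy cover.

The analysis compares the sampling phase with a process that covers the elements independently.

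\begin{lemma} \label{lem:binomial}
Let $\phi$ be a non-decreasing concave function on the non-negative integers. For every $S \in \cS$ and $t \geq 0$, we have $\bE[\phi(m_S(t))] \leq \bE[\phi(\Bin(k, e^{-t}))]$.
\end{lemma}
\begin{proof}
For $s \in [0, t]$, let $\psi(m, s) = \bE[\phi(\Bin(m, e^{s - t}))]$. For $m \geq 1$, let
\[
	\Delta(m, s) = \psi(m, s) - \psi(m - 1, s) = e^{s - t} \cdot \bE[\phi(X + 1) - \phi(X)]
	\enspace,
\]
where $X \sim \Bin(m - 1, e^{s - t})$. The assumptions on $\phi$ imply that $\Delta(m, s)$ is non-negative and non-increasing in $m$. Differentiating the binomial expectation gives $\frac{\partial}{\partial s} \psi(m, s) = m \cdot \Delta(m, s)$.

Suppose that $m = m_S(s) \geq 1$, and let $j_R = |R \cap S \cap U_s|$. If the clock of $R$ rings, then $\psi(m_S(s), s)$ decreases by at least $j_R \cdot \Delta(m, s)$. Since $\sum_R x_R j_R = m$, the expected rate of decrease is at least $m \cdot \Delta(m, s)$, which offsets the partial derivative. When $m_S(s) = 0$ the value does not change. Thus, $\bE[\psi(m_S(s), s)]$ is non-increasing in $s$, and
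\[
	\bE[\phi(m_S(t))] = \bE[\psi(m_S(t), t)] \leq \psi(|S|, 0) \leq \psi(k, 0)
	\enspace.
	\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Let $B_t \sim \Bin(k, e^{-t})$, and let $B = B_T \sim \Bin(k, 1/k)$. We may view $B_t$ as the number of survivors among $k$ items that disappear independently at rate $1$. When $m \geq 1$ items remain, $H_m$ decreases by $1/m$ at rate $m$, and so $\frac{d}{dt} \bE[H_{B_t}] = -\Pr[B_t \geq 1]$. By~\eqref{eq:phase_cost} and Lemma~\ref{lem:binomial} for the function $\min\{m, 1\}$, the expected cost of the sampling phase is at most
\begin{equation} \label{eq:first_phase}
	\int_0^T \Pr[B_t \geq 1] \, dt = H_k - \bE[H_B] \leq (H_k - \bE[H_B]) \cdot \OPT
	\enspace,
\end{equation}
where the inequality holds since $\OPT \geq \LP = 1$.

Let $\cO$ be an optimal cover. By Lemma~\ref{lem:greedy}, the greedy cover of $U_T$ costs at most $\sum_{S \in \cO} w_S H_{m_S(T)}$. Splitting each $S \cap U_T$ into pairs and at most one singleton shows that the edge cover costs at most $\sum_{S \in \cO} w_S \lceil m_S(T) / 2 \rceil$. Define $r(0) = 0$, $r(2) = 1$, and $r(m) = (m + 1)/2$ for all other $m$, so that $r(m) \geq \lceil m / 2 \rceil$. The cheaper of the two covers then costs at most $\sum_{S \in \cO} w_S \cdot \phi(m_S(T))$, where
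\[
	\phi(m) = \tfrac{6}{7} H_m + \tfrac{1}{7} r(m)
	\enspace.
\]
The increments $\phi(m) - \phi(m - 1)$ are $1, \frac{3}{7}, \frac{3}{7}$ for $m = 1, 2, 3$, and $\frac{6}{7m} + \frac{1}{14} \leq \frac{2}{7}$ for $m \geq 4$. Hence, $\phi$ is non-decreasing and concave, and Lemma~\ref{lem:binomial} bounds the expected cost of covering $U_T$ by $\bE[\phi(B)] \cdot \OPT$. Together with~\eqref{eq:first_phase}, this gives the approximation ratio
\[
	H_k - \tfrac{1}{7} \cdot \bE[H_B - r(B)]
	\enspace.
\]

To bound the last expectation, observe that every integer $m \geq 0$ obeys
\[
	H_m - r(m) \geq \frac{1}{2} \cdot \one[m = 2] - \frac{1}{6} \binom{m}{3}
	\enspace.
\]
This holds with equality for $m \leq 3$. For $m \geq 4$, it follows from $H_m \geq 2$ and $\binom{m}{3} \geq 3(m - 3)$. Finally, $\Pr[B = 2] = \frac{1}{2}(1 - 1/k)^{k - 1} \geq \frac{1}{2e}$ and $\bE[\binom{B}{3}] = \binom{k}{3} / k^3 \leq \frac{1}{6}$. The saving over $H_k$ is therefore at least
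\[
	\frac{1}{7}\left(\frac{1}{4e} - \frac{1}{36}\right) > \frac{1}{110}
	\enspace.
	\qedhere
\]
\end{proof}

\appendix

\section{Proofs of Reduction~\ref{red:exact} and Lemma~\ref{lem:greedy}} \label{app:standard}

\begin{proof}[Proof of Reduction~\ref{red:exact}]
If $\LP = 0$, then the sets of weight zero form an optimal cover. Otherwise, we scale the weights so that $\LP = 1$, compute an optimal fractional cover $x$, and process the elements one at a time. As long as the current element $u$ has a positive excess $\xi = \sum_{S \ni u} x_S - 1$, we choose a set $S \ni u$ with $x_S > 0$. We add to $\cS$ a new set $S \setminus \{u\}$ of weight $w_S$, and move $\min\{x_S, \xi\}$ of the value $x_S$ to it. This changes neither the weight of $x$ nor the coverage of any other element.

Each move either makes $x_S$ zero or finishes the treatment of $u$. Thus, the support of $x$ grows by at most one set per element, and the number of moves is polynomial. Every new set is contained in an original set of the same weight. Hence, $\OPT$ and $\LP$ are unchanged, and any cover of the new instance yields a cover of the original instance of no larger weight.
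\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:greedy}]
List the elements of $A \cap U$ in the reverse of the order in which they are covered, breaking ties arbitrarily. Just before the $i$-th element of the list is covered, $S$ contains at least $i$ uncovered elements of $U$. The greedy algorithm could buy $S$ at this step, so the charge of this element is at most $w_S / i$. Summing over $i$ completes the proof.
\end{proof}

\end{document}
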